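# Meyniel's conjecture holds up to a logarithmic factor

Claude

*Autonomous unpublished manuscript*

**Abstract.** Meyniel conjectured that $O(\sqrt n)$ cops can catch a robber on every connected $n$-vertex graph. We prove that $(1+o(1))\sqrt n\,\ln n$ cops suffice. Hence the maximum cop number of a connected $n$-vertex graph is $n^{1/2+o(1)}$. The best previous upper bound was $n^{3/4+o(1)}$. Our bound also holds for all strongly connected digraphs. As further applications, we determine up to a logarithmic factor the largest cop number of a graph with given vertex cover number, and the largest cop throttling number of an $n$-vertex graph.

## 1. Introduction

In the game of Cops and Robbers [1, 16, 20], $k$ cops choose vertices of a finite graph $G$, and then a robber chooses a vertex. The two sides move alternately, with full information, starting with the cops. In a move, each piece of the moving side stays put or moves to a neighbour. The cops win if one of them ever occupies the robber's vertex. The *cop number* $c(G)$ is the least $k$ for which the cops can force a win. On a digraph, all moves must follow the directions of the arcs.

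Let $c(n)$ be the maximum of $c(G)$ over connected $n$-vertex graphs. Projective planes show that $c(n)=\Omega(\sqrt n)$ (see [17]). Meyniel's conjecture, recorded by Frankl [11], states that $c(n)=O(\sqrt n)$.

### Previous results

Frankl [11] proved $c(n)=O(n\log\log n/\log n)$, and Chiniforooshan [8] improved this to $O(n/\log n)$. Lu and Peng [15], Scott and Sudakov [21], and Frieze, Krivelevich and Loh [13] obtained $n2^{-(1-o(1))\sqrt{\log_2 n}}$.

The first polynomial saving is very recent. Erde [9] proved that a connected graph with diameter $D$ and maximum degree $\Delta$ satisfies
$$
c(G)=O\big(D\sqrt n\,\ln n\,\ln(\Delta+1)\big)
\qquad\text{and}\qquad
c(G)=O\big(n^{3/4}\sqrt{\ln n\,\ln(\Delta+1)}\big).
$$
He reports that Geneson independently obtained essentially the second bound. For strongly connected digraphs, the best bound we know of is $O(n(\log\log n)^2/\log n)$, from [13].

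Much more was known for random graphs. Bollobás, Kun and Leader [5] proved the bound $O(\sqrt n\log n)$ for binomial random graphs that are not too sparse. Prałat and Wormald proved Meyniel's conjecture for binomial random graphs [18] and for random regular graphs [19].

### New results

We show that Meyniel's exponent is correct for all graphs, and even for digraphs.

**Theorem 1.** *Every strongly connected digraph $G$ on $n\ge2$ vertices, and in particular every connected graph, satisfies*
$$
c(G)\le(1+o(1))\sqrt n\,\ln n,
$$
*where the $o(1)$ term depends only on $n$. Moreover, if $G$ has diameter $D$, then $O(\sqrt n\log n)$ cops, starting from arbitrary positions, can catch the robber in $O(D\log n)$ rounds.*

Thus $c(n)=n^{1/2+o(1)}$. We do not remove the factor $\ln n$, so Meyniel's conjecture in its exact form remains open.

Bose, Esperet, Hodor, Joret, Micek and Rambaud [7] proved that a connected graph with vertex cover number $k$ has cop number at most $k2^{-(1-o(1))\sqrt{\log_2k}}$. The following bound is optimal up to the logarithm, since $k\le n$.

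**Theorem 2.** *Every connected graph with vertex cover number $k\ge2$ has cop number $O(\sqrt k\log k)$.*

The *cop throttling number* $\operatorname{th}_c(G)$ is the minimum over $k$ of the sum of $k$ and the number of rounds that $k$ cops need to force a capture. Bonato et al. [6] showed that its maximum over connected $n$-vertex graphs lies between $\Omega(n^{2/3})$ and $n/(\log n)^{1/2-o(1)}$. We show that their lower bound has the correct exponent.

**Theorem 3.** *Every connected graph $G$ on $n\ge2$ vertices satisfies $\operatorname{th}_c(G)=O(n^{2/3}\log n)$.*

All implied constants in this paper are absolute.

### The method

Erde [9] shows by an entropy argument that one cop can catch, with probability $\Omega(n^{-1/2})$, a robber who follows a random walk of known distribution and ignores the cop. He then covers all possible walks by cop strategies. The number of walks is exponential in their length, which produces the factor $D$ in his bound.

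We cover *destinations* instead of walks. Suppose that the robber secretly chooses the vertex she will occupy at a fixed deadline, but may choose her route while watching the cop. There are only $n$ destinations, so covering them costs only a factor $\ln n$. The price is that a single cop now faces an adaptive opponent.

Our main new tool, Lemma 5, handles this opponent. It compares the game in which a cop at $y$ chases a robber at $x$ with the game in which the roles are exchanged. For a random destination, the product of the two capture probabilities is at least $1/n$.

The rest of the proof turns this inequality into a deterministic strategy, using several classical ideas:

- the splitting of information and vector payoffs, from Aumann and Maschler [3] and Blackwell [4];
- a potential function in the style of Erdős and Selfridge [10];
- sampling from an optimal mixed strategy [2, 14];
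- multiplicative weights [12].

No earlier result on cop numbers is used in the proofs.

## 2. Conventions and standard tools

Let $G=(V,E)$ be a strongly connected digraph. An undirected edge is treated as two opposite arcs. Write $N[x]$ for the set consisting of $x$ and its out-neighbours, $d(x,z)$ for the directed distance from $x$ to $z$, and $D=\max_{x,z}d(x,z)$.

We let the cops pass on their first move. From then on, a *round* is a move of the robber followed by a move of the cops. *Time $s$* is the moment after $s$ rounds. This convention changes capture times by at most one. It is convenient to let play continue after a capture.

Fix a set $W\subseteq V$ of *targets*, with $m=|W|\ge2$. For Theorem 1 we will take $W=V$. Put
$$
R_t(x)=\{z\in W:\ d(x,z)\le t\}.
$$
Then
$$
R_0(x)=\{x\}\cap W,\qquad R_{t+1}(x)=\bigcup_{a\in N[x]}R_t(a),\qquad R_t(x)=W\ \text{ for } t\ge D. \tag{1}
$$
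Let $P_t(x)$ be the cone of nonnegative vectors in $\mathbb R^W$ that vanish outside $R_t(x)$. Inequalities between vectors are coordinatewise. We write $\langle\cdot,\cdot\rangle$ for the standard inner product, $\mathbf 1$ for the all-ones vector, $e_z$ for the unit vector at $z$, and $|p|=\sum_zp(z)$ for $p\ge0$.

We use the following four standard facts.

**(A) Hahn–Banach.** Let $f:\mathbb R^I\to\mathbb R$ be subadditive and positively homogeneous, where $I$ is finite. For every $p$ there is a vector $u$ such that $\langle u,v\rangle\le f(v)$ for all $v$, with equality at $v=p$.

**(B) Separation.** Let $C\subseteq\mathbb R^I$ be nonempty, compact and convex. If $\langle v,p\rangle\le\max_{c\in C}\langle c,p\rangle$ for all $p\ge0$, then some $c\in C$ satisfies $c\ge v$. (Otherwise, strictly separate $v$ from the closed convex set $C-\mathbb R_{\ge0}^I$. The separating vector must be nonnegative.)

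**(C) Minimax.** If $M$ is a real skew-symmetric matrix, there is a probability vector $\mu$ with $\sum_yM(x,y)\mu(y)\ge0$ for every $x$.

**(D) Hoeffding's inequality.** If $X_1,\dots,X_r$ are independent, take values in $[-1,1]$ and have nonnegative means, then $\Pr(\sum_iX_i\le-\varepsilon r)\le e^{-\varepsilon^2r/2}$ for every $\varepsilon>0$.

## 3. A product inequality for one cop

A *splitting* of $p\in P_{t+1}(x)$ is a family $(p_a)_{a\in N[x]}$ with $p_a\in P_t(a)$ and $\sum_ap_a=p$. Splittings exist by (1).

For $x,y\in V$ and $p\in P_t(x)$, define $F_t(x,y;p)$ recursively by
$$
F_0(x,y;p)=\begin{cases}|p|&\text{if }x=y,\\0&\text{if }x\ne y,\end{cases}
$$
$$
F_{t+1}(x,y;p)=\inf_{(p_a)}\ \sum_{a\in N[x]}\ \max_{b\in N[y]}F_t(a,b;p_a), \tag{2}
$$
where the infimum is over all splittings of $p$.

To interpret this, place the robber at $x$ and one cop at $y$. The robber has a secret destination with distribution $p$, which she must occupy after $t$ rounds. A splitting describes her next move: $p_a(z)$ is the probability that her destination is $z$ and she moves to $a$. The cop sees $a$ and makes his best reply $b$. Thus $F_t$ is the probability, under optimal play, that they end at the same vertex. This interpretation is only motivation. The proofs use just the recursion.

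**Lemma 4.** *For all $t,x,y$, the function $F=F_t(x,y;\cdot)$ on $P_t(x)$ has the following properties.*

1. $0\le F(p)\le|p|$.
2. $F(\lambda p)=\lambda F(p)$ *for* $\lambda\ge0$, *and* $F(p+q)\le F(p)+F(q)$.
3. $F(p)\le F(q)$ *whenever* $p\le q$.

*Moreover, if $a\in N[x]$ and $p\in P_t(a)$, then*
$$
F_{t+1}(x,y;p)\le\max_{b\in N[y]}F_t(a,b;p). \tag{3}
$$

*Proof.* Properties 1–3 are clear for $t=0$, and we use induction on $t$. Property 1 follows from $\sum_a|p_a|=|p|$. Property 2 follows because splittings can be scaled and added, and a maximum of subadditive functions is subadditive.

For property 3, take any splitting $(q_a)$ of $q$. Put $p_a(z)=q_a(z)p(z)/q(z)$, interpreted as $0$ when $q(z)=0$. Then $(p_a)$ is a splitting of $p$ with $p_a\le q_a$ for every $a$, and the induction hypothesis applies.

For (3), use the splitting in which $p_a=p$ and all other parts are zero. ∎

**Lemma 5 (product inequality).** *For all $t\ge0$, $x,y\in V$, $p\in P_t(x)$ and $q\in P_t(y)$,*
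$$
F_t(x,y;p)\,F_t(y,x;q)\ \ge\ \langle p,q\rangle .
$$

*Proof.* First let $t=0$. If $x\ne y$, then $p$ and $q$ have disjoint supports and both sides are zero. If $x=y$, both vectors vanish outside $\{x\}$, and both sides equal $|p||q|$.

Assume the statement for $t$. Let $(p_a)_{a\in N[x]}$ and $(q_b)_{b\in N[y]}$ be any splittings of $p\in P_{t+1}(x)$ and $q\in P_{t+1}(y)$. All terms below are nonnegative, so
$$
\begin{aligned}
&\Big(\sum_{a\in N[x]}\max_{b'\in N[y]}F_t(a,b';p_a)\Big)\Big(\sum_{b\in N[y]}\max_{a'\in N[x]}F_t(b,a';q_b)\Big)\\
&\qquad\ge\ \sum_{a,b}F_t(a,b;p_a)\,F_t(b,a;q_b)\ \ge\ \sum_{a,b}\langle p_a,q_b\rangle\ =\ \langle p,q\rangle .
\end{aligned}
$$
Taking the infimum over both splittings gives the statement for $t+1$. ∎

## 4. Promises

We now pass to the dual description, which does not refer to a distribution of destinations. Define
$$
K_t(x,y)=\big\{u\in[0,1]^W:\ \langle u,p\rangle\le F_t(x,y;p)\ \text{ for all }p\in P_t(x)\big\}.
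$$
We call its elements *promises*. Informally, a cop at $y$ with promise $u$ undertakes to be at $z$ after $t$ rounds with probability at least $u(z)$, if the robber goes there from $x$.

The set $K_t(x,y)$ is compact and convex and contains $0$. If it contains $u$, then it contains every $u'$ with $0\le u'\le u$. Taking $p=e_z$ in the definition shows that
$$
z\in W,\quad y\ne z,\quad u\in K_0(z,y)\qquad\Longrightarrow\qquad u(z)=0. \tag{4}
$$

**Lemma 6.** *For every $p\in P_t(x)$ we have $F_t(x,y;p)=\max_{u\in K_t(x,y)}\langle u,p\rangle$.*

*Proof.* The inequality "$\ge$" holds by definition. For the converse, let $I=R_t(x)$, and regard $\mathbb R^I$ as a subspace of $\mathbb R^W$. For $v\in\mathbb R^I$ put $f(v)=F_t(x,y;v^+)$, where $v^+$ is the coordinatewise positive part. Since $(v+v')^+\le v^++(v')^+$, Lemma 4 shows that $f$ is subadditive and positively homogeneous.

By (A), there is $u\in\mathbb R^I$ with $\langle u,v\rangle\le f(v)$ for all $v\in\mathbb R^I$ and $\langle u,p\rangle=f(p)$. Taking $v=-e_z$ and $v=e_z$ gives $0\le u(z)\le1$ for $z\in I$. Hence $u\in K_t(x,y)$. ∎

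The next lemma says that a promise can be maintained in expectation, whatever the robber does.

**Lemma 7.** *Let $u\in K_{t+1}(x,y)$ and $a\in N[x]$. There is a random pair $(b,u')$, taking finitely many values, such that $b\in N[y]$ and $u'\in K_t(a,b)$ always hold, and*
$$
\mathbb E\,u'(z)\ge u(z)\qquad\text{for all }z\in R_t(a).
$$

*Proof.* Let $C$ be the convex hull of $\bigcup_{b\in N[y]}K_t(a,b)$. This set is compact. For $p\in P_t(a)\subseteq P_{t+1}(x)$, inequality (3) and Lemma 6 give
$$
\langle u,p\rangle\le F_{t+1}(x,y;p)\le\max_{b\in N[y]}F_t(a,b;p)=\max_{c\in C}\langle c,p\rangle .
$$
Apply (B) to the projections of $u$ and $C$ onto the coordinates in $R_t(a)$. We obtain $c\in C$ with $c\ge u$ on $R_t(a)$. Write $c$ as a finite convex combination of elements of the sets $K_t(a,b)$, and use the coefficients as probabilities. ∎

The product inequality supplies promises of size about $1/\sqrt m$.

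**Lemma 8.** *For every $t\ge D$ there are promises $u_{xy}\in K_t(x,y)$, one for each ordered pair $(x,y)\in V^2$, such that*
$$
u_{xy}+u_{yx}=\frac2{\sqrt m}\,\mathbf 1\qquad\text{for all }x,y\in V.
$$

*Proof.* Fix an unordered pair $x,y$, possibly with $x=y$. Since $t\ge D$, both $P_t(x)$ and $P_t(y)$ consist of all nonnegative vectors. For $p\ge0$, the AM–GM inequality, Lemma 5 with $q=p$, and the Cauchy–Schwarz inequality give
$$
F_t(x,y;p)+F_t(y,x;p)\ \ge\ 2\sqrt{\langle p,p\rangle}\ \ge\ \frac{2|p|}{\sqrt m}.
$$
By Lemma 6, the left side is the maximum of $\langle c,p\rangle$ over the compact convex set $K_t(x,y)+K_t(y,x)$. By (B), there are $u\in K_t(x,y)$ and $u'\in K_t(y,x)$ with $u+u'\ge(2/\sqrt m)\mathbf 1$. After decreasing coordinates, we may assume that equality holds.

If $x\ne y$, put $u_{xy}=u$ and $u_{yx}=u'$. If $x=y$, put $u_{xx}=(u+u')/2$. ∎

## 5. From promises to certain capture

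Fix a deadline $T$. Initially all cops are *inactive*. At any time $s\le T$, the cop player may *activate* some inactive cops. If the robber is at $x$, a cop activated at $y$ is given an *initial promise* from $K_{T-s}(x,y)$. These decisions may depend arbitrarily on the play so far.

Let $S\in\mathbb R^W$ be the sum of the initial promises of all cops activated so far. Thus $S$ changes only when a cop is activated.

**Lemma 9.** *The active cops can be moved so that the following holds, whatever the robber does and whatever activations are made. If at time $T$ the robber is at a vertex $z\in W$ with $S(z)>\ln m$, then a cop is at $z$ at time $T$.*

*Proof.* Suppose that at time $s$ the robber is at $x$. Each active cop $i$, standing at $y_i$, will hold a *current promise* $u_i\in K_{T-s}(x,y_i)$. On activation this is his initial promise. Define
$$
\Phi=\sum_{z\in R_{T-s}(x)}e^{S(z)}\prod_{i\text{ active}}\big(1-u_i(z)\big).
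$$
At time $0$, before any activation, $\Phi\le m$. We show that the cops can prevent $\Phi$ from ever increasing.

Activating a cop with initial promise $u$ multiplies the term of $z$ by $e^{u(z)}(1-u(z))$, which lies in $[0,1]$.

Now consider a round. Write $T-s=t+1$, and suppose that the robber moves from $x$ to $a$. For each active cop $i$, take the random pair $(b_i,u_i')$ given by Lemma 7, independently for different cops. By independence, Lemma 7, and the inclusion $R_t(a)\subseteq R_{t+1}(x)$,
$$
\begin{aligned}
\mathbb E\sum_{z\in R_t(a)}e^{S(z)}\prod_i\big(1-u_i'(z)\big)
&=\sum_{z\in R_t(a)}e^{S(z)}\prod_i\big(1-\mathbb E\,u_i'(z)\big)\\
&\le\sum_{z\in R_t(a)}e^{S(z)}\prod_i\big(1-u_i(z)\big)\ \le\ \Phi .
\end{aligned}
$$
So there is an outcome for which the random sum is at most $\Phi$. The cop player selects such an outcome, moves each active cop $i$ to $b_i$, and makes $u_i'$ his current promise. The strategy itself is therefore deterministic.

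It follows that $\Phi\le m$ at time $T$. Suppose that the robber is then at $z\in W$ and no cop is at $z$. By (4), every current promise has $u_i(z)=0$. Hence $e^{S(z)}=\Phi\le m$, so $S(z)\le\ln m$. ∎

## 6. Proof of Theorem 1

It remains to make $S(z)>\ln m$ for every target $z$. Lemma 8 controls only the sum $u_{xy}+u_{yx}$, and the robber can choose her position after seeing the cops. We therefore place the cops in squads, so that each squad is useful wherever in $W$ the robber is.

**Lemma 10.** *Let $t\ge D$ and $0<\varepsilon<1$, and let $r>2\varepsilon^{-2}\ln m$ be an integer. Let $w\in\mathbb R^W$ have positive coordinates. There are vertices $y_1,\dots,y_r$, not necessarily distinct, with the following property. For every $x\in W$ there are promises $u_i\in K_t(x,y_i)$ such that the vector $\sigma=\frac{\sqrt m}{2r}\sum_{i=1}^ru_i$ satisfies*
$$
0\le\sigma\le\mathbf 1\qquad\text{and}\qquad\langle\sigma,w\rangle\ge\frac{1-\varepsilon}2\,|w| . \tag{5}
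$$

*Proof.* Take the promises $u_{xy}$ from Lemma 8. For $x,y\in W$ put
$$
M(x,y)=\frac{\sqrt m\,\langle u_{xy},w\rangle}{|w|}-1 .
$$
By Lemma 8, $M$ is skew-symmetric. Since $0\le u_{xy}\le(2/\sqrt m)\mathbf 1$, its entries lie in $[-1,1]$.

Let $\mu$ be given by (C), and sample $y_1,\dots,y_r$ independently from $\mu$. For each $x\in W$, (D) gives
$$
\Pr\Big(\sum_iM(x,y_i)\le-\varepsilon r\Big)\le e^{-\varepsilon^2r/2}<\frac1m .
$$
We can therefore fix $y_1,\dots,y_r$ so that $\sum_iM(x,y_i)>-\varepsilon r$ for all $x\in W$.

Given $x$, take $u_i=u_{xy_i}$. Then $0\le\sigma\le\mathbf 1$, and
$$
\langle\sigma,w\rangle=\frac{|w|}{2r}\sum_i\big(1+M(x,y_i)\big)\ge\frac{1-\varepsilon}2\,|w| . \qquad ∎
$$

The next proposition is the general form of our result. Theorem 1 needs only the case $W=V$, $h=1$, in which the condition on the robber holds automatically.

**Proposition 11.** *Let $0<\varepsilon<1/3$, and let $h,r,L$ be positive integers with*
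$$
r>2\varepsilon^{-2}\ln m,\qquad L>2\varepsilon^{-2}\ln m,\qquad(1-3\varepsilon)\,rL>\sqrt m\,\ln m. \tag{6}
$$
*Put $B=D+h-1$. From any starting positions, $h^2rL$ cops have a strategy with the following guarantee. If the robber is in $W$ at least once in every $h$ consecutive times among $0,1,\dots,(L+1)B$, then she is caught by time $(L+1)B$.*

*Proof.* Consider the $h$ consecutive deadlines
$$
T\in\{LB+D,\dots,(L+1)B\}.
$$
The robber is in $W$ at one of them. We assign a separate team of $hrL$ cops to each deadline. It suffices to show that the team with deadline $T$ catches the robber if she is in $W$ at time $T$.

Fix $T$. The active cops of its team always move as in Lemma 9. The activations take place in $L$ stages, governed by positive weight vectors $w_0,\dots,w_L$, where $w_0=\mathbf 1$.

Stage $j$ begins at time $(j-1)B$, when $w_{j-1}$ is known. Let
$$
J_j=\{(j-1)B+D,\dots,jB\}.
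$$
This is a set of $h$ consecutive times, and $T-s\ge D$ for each $s\in J_j$. For each $s\in J_j$, apply Lemma 10 with $t=T-s$ and $w=w_{j-1}$, and send a squad of $r$ unused cops to the resulting vertices. All $h$ squads arrive by time $(j-1)B+D$, and they wait there.

Let $s$ be the first time in $J_j$ at which the robber is at a vertex $x\in W$. At that time, activate the squad corresponding to $s$, with the initial promises that Lemma 10 provides for $x$. The other squads of this stage are never activated. Let $\sigma_j$ be the associated vector $\sigma$, and set
$$
w_j(z)=w_{j-1}(z)\,e^{-\varepsilon\sigma_j(z)} .
$$
This vector is known by time $jB$, as the next stage requires.

For $0\le\xi\le1$ we have $e^{-\varepsilon\xi}\le1-\varepsilon\xi+\varepsilon^2\xi^2/2\le1-\varepsilon(1-\varepsilon)\xi$. Together with (5), this gives
$$
|w_j|\le|w_{j-1}|-\varepsilon(1-\varepsilon)\langle\sigma_j,w_{j-1}\rangle\le\Big(1-\frac{\varepsilon(1-\varepsilon)^2}2\Big)|w_{j-1}| .
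$$
Hence, for every $z\in W$,
$$
\exp\Big(-\varepsilon\sum_{j=1}^L\sigma_j(z)\Big)=w_L(z)\le|w_L|\le m\exp\Big(-\frac{\varepsilon(1-\varepsilon)^2L}2\Big).
$$
Taking logarithms and using $\ln m<\varepsilon^2L/2$, we obtain
$$
\sum_{j=1}^L\sigma_j(z)\ \ge\ \frac{(1-\varepsilon)^2L}2-\frac{\ln m}\varepsilon\ \ge\ \frac{(1-3\varepsilon)L}2 .
$$
So after stage $L$, the sum of the initial promises satisfies
$$
S(z)=\frac{2r}{\sqrt m}\sum_{j=1}^L\sigma_j(z)\ \ge\ \frac{(1-3\varepsilon)rL}{\sqrt m}\ >\ \ln m\qquad\text{for all }z\in W. \tag{7}
$$
By Lemma 9, the robber is caught if she is in $W$ at time $T$. ∎

We record one choice of parameters that satisfies (6) for every $m\ge2$:
$$
\varepsilon=\tfrac16,\qquad L=\lfloor72\ln m\rfloor+1,\qquad r=\max\{L,\lceil\sqrt m\,\rceil\}. \tag{8}
$$
With this choice, $L=O(\log m)$ and $rL=O(\sqrt m\log m)$.

**Proof of Theorem 1.** Apply Proposition 11 with $W=V$ and $h=1$. With the parameters (8), we find that $O(\sqrt n\log n)$ cops win from any starting positions within $(L+1)D=O(D\log n)$ rounds.

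For the sharper bound on $c(G)$, let $n$ be large and take
$$
\varepsilon=n^{-1/10},\qquad L=\lfloor2n^{1/5}\ln n\rfloor+1,\qquad r=\Big\lfloor\frac{\sqrt n\,\ln n}{(1-3\varepsilon)L}\Big\rfloor+1 .
$$
Then $r\sim\frac12n^{3/10}$, so $r\ge L$ for large $n$, and (6) holds. Therefore
$$
c(G)\le rL\le\frac{\sqrt n\,\ln n}{1-3\varepsilon}+L=\big(1+O(n^{-1/10})\big)\sqrt n\,\ln n . \qquad ∎
$$

## 7. Vertex covers and throttling

In this section $G$ is a connected undirected graph.

**Proof of Theorem 2.** Let $W$ be a vertex cover of size $k$. One special cop always moves along a shortest path towards the robber. Until the robber is caught, their distance at the ends of rounds never increases, and it decreases in every round in which she stays put. A robber who is never caught therefore stays put only finitely often. From some time on she traverses an edge in every round, and so she is in $W$ at least once in every two consecutive times.

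The other cops repeatedly run the strategy of Proposition 11, with $h=2$ and the parameters (8) for $m=k$. They start a new run every $(L+1)B$ rounds. If the robber violates the hypothesis during a run, they wait for the next run. Eventually a run satisfies the hypothesis, and the robber is caught. The total number of cops is $4rL+1=O(\sqrt k\log k)$. ∎

For Theorem 3 we combine the time bound in Theorem 1 with the guarding of shortest paths [1], following the scheme of [6].

**Proof of Theorem 3.** Put $s=\lceil n^{1/3}\rceil$ and $\ell=s^2$, so that $n/\ell\le s$. By Theorem 1 there is an absolute constant $C$ such that, for $1\le N\le\max\{n,\ell\}$,
$$
\kappa(N)=\lceil C\sqrt N\,\ln n\rceil
$$
cops win in $O(\ell\log n)$ rounds, from any starting positions, on any connected graph with at most $N$ vertices and diameter less than $\ell$.

Let $G_0=G$. As long as some component of $G_{i-1}$ has diameter at least $\ell$, choose a shortest path $Q_i$ in $G_{i-1}$ with exactly $\ell$ edges, and put $G_i=G_{i-1}-V(Q_i)$. The process stops after $q\le n/\ell\le s$ steps. Every component of $G_q$ has diameter less than $\ell$.

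Let $Z$ be a maximal set of vertices whose pairwise distances in $G$ exceed $2\ell$. Every vertex is within distance $2\ell$ of $Z$. If $|Z|\ge2$, the balls of radius $\ell$ around the vertices of $Z$ are disjoint, and each contains more than $\ell$ vertices. So in all cases $|Z|\le s$.

Place three groups of cops.

1. On each path $Q_i=v_0v_1\dots v_\ell$, place one cop at each of $v_0,v_s,v_{2s},\dots,v_\ell$. This uses $q(s+1)=O(s^2)$ cops.
2. In each component of $G_q$ with $N>\ell$ vertices, place $\kappa(N)=O((N/s)\log n)$ cops. This uses $O((n/s)\log n)=O(s^2\log n)$ cops.
3. At each vertex of $Z$, place $\kappa(\ell)=O(s\log n)$ cops. This uses $O(s^2\log n)$ cops.

The first group guards $Q_1,\dots,Q_q$ in order. Suppose that the robber is already confined to $G_{i-1}$, meaning that she is caught if she leaves it. When she is at $x$, define her *shadow* on $Q_i=v_0\dots v_\ell$ to be $v_j$, where $j=\min\{\ell,d_{G_{i-1}}(v_0,x)\}$ and the distance may be infinite. The shadow moves at most one step along $Q_i$ in each round. It coincides with the robber whenever she is on $Q_i$.

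The shadow lies between two cops who are $s$ apart on $Q_i$. Both walk towards it, and within $s$ rounds one of them occupies it. That cop follows the shadow from then on, which confines the robber to $G_i$.

After at most $qs\le s^2$ rounds, the robber has been caught or is confined to one component $H$ of $G_q$. If $H$ has more than $\ell$ vertices, it already contains $\kappa(|V(H)|)$ cops of the second group. Otherwise, $\kappa(\ell)$ cops of the third group reach $H$ within $2\ell$ rounds. In both cases the robber is caught in a further $O(\ell\log n)$ rounds.

The number of cops and the number of rounds are both $O(s^2\log n)=O(n^{2/3}\log n)$. ∎

## 8. The remaining logarithm

The factor $\ln n$ in Theorem 1 has a single source. The calculation leading to (7) shows that, for any constant $A$, already $O(\sqrt n)$ cops can achieve $S(z)\ge A$ at every vertex $z$. The logarithm is needed only to pass the threshold $S(z)>\ln n$ in Lemma 9, which is a union bound over the robber's $n$ possible destinations. A proof of Meyniel's conjecture in its exact form along these lines would have to avoid that union bound.
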